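\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\Af{\mathcal A}
\newcommand\Aut{\operatorname{\sf Aut}}
\newcommand\cf{\curlywedge}
\newcommand\dip{\operatorname{\sf dip}}
\newcommand\DL{\mathsf{DL}}
\newcommand\ee{\mathbf e}
\newcommand\ep{\varepsilon}
\newcommand\hor{\mathfrak h}
\newcommand\Hor{\mathfrak H}
\newcommand\kk{\mathbf k}
\newcommand\lle{\preccurlyeq}
\newcommand\Pol{\mathsf S}
\newcommand\R{\mathbb R}
\newcommand\rh{\varrho}
\newcommand\T{\mathbb T}
\newcommand\up{\mathfrak u}
\newcommand\Z{\mathbb Z}

\numberwithin{equation}{section}
\newtheoremstyle{res}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}}
\newtheoremstyle{rem}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}}
\theoremstyle{res}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
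\theoremstyle{rem}
\newtheorem{dfn}[equation]{Definition.}
\newtheorem{rmk}[equation]{Remark.}

\begin{document}
\title{Rigidity of horocyclic products of three or more trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 05C25, 20E08, 22D05}
\keywords{Diestel-Leader graph, horocyclic product, quasi-isometric embedding,
Cayley graph}

\begin{abstract}
Let $\DL(q_1,\dots,q_d)$ be the horocyclic product of $d\ge3$ homogeneous trees
with branching numbers $q_i\ge2$. We prove that every quasi-isometric embedding
of this graph into another such product of $d$ trees is, up to bounded error and
a permutation of the factors, a product of similarities of the trees with one
common ratio. This yields the quasi-isometry classification of all these graphs.
It also shows that $\DL(q_1,\dots,q_d)$ is quasi-isometric with a Cayley graph,
or with any unimodular compactly generated group, only when all $q_i$ are equal.
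If they are all equal to $q$, then the graph itself is a Cayley graph for only
finitely many $d$, and for $q=2$ only when $d\le3$. These results answer three
questions of Bartholdi, Neuhauser and Woess.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $\T_q$ be the tree with constant degree $q+1\ge3$. After the choice of an
end, each vertex has one predecessor and $q$ successors, and there is a
\emph{Busemann function} $\hor:\T_q\to\Z$ which increases by $1$ from a vertex to
its successors. Given $T_i=\T_{q_i}$ for $i=1,\dots,d$, their \emph{horocyclic
product} is
\[
\DL(q_1,\dots,q_d)=\{x\in T_1\times\dots\times T_d:
\hor(x_1)+\dots+\hor(x_d)=0\}.
\]
An edge of this graph replaces one coordinate by a successor and another one by
its predecessor. We write $\DL_d(q)$ when all $q_i$ equal $q$.

The case $d=2$ is due to {\sc Diestel and Leader}~\cite{DiLe}. For general $d$,
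{\sc Bartholdi, Neuhauser and Woess} \cite[(2.15), (3.17), (3.21)]{BNW} proved
the following. If the $q_i$ are not all equal, then the graph is not a Cayley
graph. The graph $\DL_d(q)$ is always quasi-isometric with a Cayley graph, and it
is a Cayley graph provided that
\begin{equation}\label{BNWcond}
d\le w+1\quad\text{for every maximal prime power $w$ dividing $q$.}
\end{equation}
Three questions are left open in \cite[(3.22)]{BNW}.
\begin{enumerate}
\item[(a)] Is every $\DL_d(q)$ a Cayley graph? The smallest undecided case is
$\DL_4(2)$.
\item[(b)] Can two of these graphs be quasi-isometric only when their parameters
are, up to order, of the form $(p_1^r,\dots,p_d^r)$ and $(p_1^s,\dots,p_d^s)$?
\item[(c)] Does quasi-isometry with a Cayley graph force $q_1=\dots=q_d$?
\end{enumerate}

For two trees, (b) and (c) were settled by {\sc Eskin, Fisher and Whyte}
\cite{EFW1,EFW2} with their method of coarse differentiation.
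{\sc Ferragut}~\cite{Fe} extended it to more general products of two factors with
unequal growth, and {\sc Deng and Ni}~\cite{DeNi} deduced that locally compact
groups quasi-isometric with such products are non-unimodular. In higher rank,
{\sc Peng}~\cite{Pe} treated a class of unimodular solvable Lie groups; for
polycyclic groups see also the recent preprint \cite{OA}. The result closest to
ours is the theorem of Peng stated by {\sc Dymarz, Peng and Taback}~\cite{DPT},
with a sketch of proof: quasi-isometries of $\DL_d(q)$ onto itself are close to
product maps. It concerns equal branching numbers and coarsely surjective maps.
Regarding (a), {\sc Caprace and Vast}~\cite{CaVa} have recast the construction
behind \eqref{BNWcond} in arithmetic terms. We know of no earlier example of a
$\DL_d(q)$ that is not a Cayley graph.

In \S\ref{embed} we state our main result, Theorem~\ref{main}. For $d\ge3$ and
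\emph{arbitrary} branching numbers, every quasi-isometric \emph{embedding}
between two horocyclic products of $d$ trees is close to a product of rough
similarities with a common ratio. Surjectivity plays no role. This is special to
$d\ge3$: the statement is false for two trees.

The proof occupies two sections. In \S\ref{lip} we show that a Lipschitz map of a
Euclidean simplex with a certain separation property is affine. In
\S\ref{sheets} a pigeonhole argument shows that the Busemann functions of the
target have this property, in the limit, on randomly chosen flat simplices of the
source. The general plan of controlling heights first at typical points and then,
by comparing scales, at all points comes from \cite{EFW1,EFW2}. However, we use
neither coarse differentiation nor any volume estimate in the target.

In \S\ref{classes} we deduce that the answer to (b) and (c) is ``yes'' for all
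$d\ge3$ (Theorems \ref{classif} and \ref{unimod}). In (c), one may replace Cayley
graphs by unimodular compactly generated groups.

Finally, \S\ref{Cay}, which is independent of \S\S\ref{lip}--\ref{classes}, shows
that the answer to (a) is ``no'' (Theorem~\ref{cayley}). Condition
\eqref{BNWcond} is necessary for groups that do not permute the trees. For
arbitrary groups it is necessary up to a factor of order $\log w$, and it is
exactly necessary when $q=2$. For other $q$ we do not close this gap.

\section{Quasi-isometric embeddings}\label{embed}

We write $\rh$ for the distance in a tree, $u\lle v$ if $u$ is an ancestor of $v$
(possibly $u=v$), and $u\cf v$ for the maximal common ancestor. Put
$\up(u,v)=\hor(u)-\hor(u\cf v)$, so that $\rh(u,v)=\up(u,v)+\up(v,u)$. We shall
use the inequality
$\hor(u\cf v)\ge\min\{\hor(u\cf v'),\hor(v'\cf v)\}$, and the following
stability property:
\begin{equation}\label{stable}
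\min\{\hor(u\cf\bar u),\,\hor(v\cf\bar v)\}>\hor(u\cf v)
\quad\Longrightarrow\quad \bar u\cf\bar v=u\cf v .
\end{equation}
Indeed, $u$ and $\bar u$ then descend from one successor of $u\cf v$, while $v$
and $\bar v$ descend from another one.

On $X=\prod_iT_i$ we define $\lle$ and $\cf$ coordinatewise, and set
$\rh(x,y)=\sum_i\rh(x_i,y_i)$ and $\Hor(x)=(\hor(x_1),\dots,\hor(x_d))$. The
\emph{size} of $a\in X$ is $R=-\sum_i\hor(a_i)$. If $R\ge0$, the
\emph{polyhedron} of $a$ is, as in \cite[\S5]{BNW},
\[
\Pol(a)=\{x\in\DL:a\lle x\},\qquad\text{where } \DL=\DL(q_1,\dots,q_d).
\]
Any $x,y\in\DL$ lie in $\Pol(a)$ for $a=x\cf y$, whose size is $R=\rh(x,y)/2$.
From any point of $\Pol(a)$ one can move all coordinates $i\ne1$ to $a_i$ while
descending in $T_1$, and then move the first one to $a_1$ while descending along
a fixed ray in $T_2$. This takes at most $2R$ steps and always ends at the same
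vertex. Hence the graph metric of $\DL$ lies between $\rh/2$ and $2\rh$, and we
may work with $\rh$.

Let $\DL'=\DL(q_1',\dots,q'_{d'})$, with trees $T'_j$. A map $f:\DL\to\DL'$ is a
quasi-isometric embedding precisely when, for some $K\ge1$,
\[
K^{-1}\rh(x,y)-K\le\rh(fx,fy)\le K\rh(x,y)\quad\text{for all }x,y .
\]
We then call $f$ a \emph{$K$-embedding}. We write $f_jx\in T_j'$ for the
coordinates of $fx$, and $\Phi=\Hor\circ f$, with components $\Phi_j$. Since
neighbours have images at distance at most $2K$,
\begin{equation}\label{path}
\Phi_j\ge s\text{ along some path from $x$ to $y$}
\quad\Longrightarrow\quad\hor(f_jx\cf f_jy)\ge s-K .
\end{equation}

\begin{dfn}
A map $g:\T_q\to\T_{q'}$ is a \emph{rough similarity} with \emph{ratio} $c>0$ and
\emph{error} $C$ if there is $\beta\in\R$ such that
\[
|\hor(gu\cf gv)-c\,\hor(u\cf v)-\beta|\le C\quad\text{for all }u,v\in\T_q .
\]
\end{dfn}

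The case $u=v$ is included. Thus $g$ multiplies both $\up$ and $\rh$ by $c$, up
to an additive error of at most $4C$.

\begin{thm}\label{main}
Let $d\ge3$, and let $f:\DL(q_1,\dots,q_d)\to\DL(q'_1,\dots,q'_{d'})$ be a
$K$-embedding. Then $d'\ge d$. If $d'=d$, then there are a permutation $\pi$, a
number $c\in[1/K,2K]$, and rough similarities $g_i:T_i\to T'_{\pi(i)}$ with ratio
$c$ and error $C$, such that
\[
\rh\bigl(f_{\pi(i)}x,\,g_ix_i\bigr)\le C
\quad\text{for all $x\in\DL$ and all $i$.}
\]
The constant $C$ depends only on $K$ and $d$.
\end{thm}

Conversely, a product of rough similarities with a common ratio maps $\DL$ into a
bounded neighbourhood of $\DL'$, and so gives a quasi-isometric embedding. The
description is therefore complete.

\begin{rmk}
The theorem fails for $d=2$. Let $\gamma(n)=\max\{n,2n\}$. By stretching edges
into paths of length two, one obtains embeddings $g_1,g_2$ of $\T_q$ into itself
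which preserve $\cf$ and satisfy $\hor(g_1v)=\gamma(\hor(v))$ and
$\hor(g_2v)=-\gamma(-\hor(v))$. Their product embeds $\DL_2(q)$
quasi-isometrically into itself, and it has no ratio.
\end{rmk}

\section{Lipschitz maps of a simplex}\label{lip}

Let $d\ge3$ and $V=\{t\in\R^d:\sum_it_i=0\}$, with the $\ell^1$-norm. Any two of
the coordinate functions $t_i$ are linearly independent on $V$. For
$a\in[-\infty,\infty)^d$, put $\Sigma(a)=\{t\in V:t_i>a_i\text{ for all }i\}$. A
\emph{simplex} is a bounded non-empty set of this form. Paths in $V$ are
polygonal. For a path $P$ starting at $z$ and a function $\psi$, let
$\dip_P\psi=\psi(z)-\min_P\psi$.

\begin{dfn}
Let $U$ be a simplex or $U=V$. A map $\phi:U\to\R^{d'}$ is \emph{admissible} if
its components are $K$-Lipschitz, $\sum_j\phi_j=0$, and the following holds for
all $z\in U$, all $i$ and all $u>0$. If $P_1,\dots,P_{d'}$ are paths in $U$
starting at $z$, each of which meets $\{t:t_i\le z_i-u\}$, then
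\begin{equation}\label{sep}
\sum_j\dip_{P_j}\phi_j\ge u/K .
\end{equation}
When $d'=d$, a map $\phi:U\to V$ is \emph{standard} if
$\phi_{\pi(i)}(t)=c\,t_i+\beta_i$ for a permutation $\pi$, a number
$c\in[1/K,2K]$ and constants $\beta_i$.
\end{dfn}

\begin{pro}\label{affine}
If $\phi$ is admissible on a simplex, then $d'\ge d$. If $d'=d$, then $\phi$ is
standard.
\end{pro}

Admissibility passes to restrictions. It also passes to \emph{blow-ups} at $z$,
that is, to locally uniform limits on $V$ of the maps
$v\mapsto(\phi(z+\lambda v)-\phi(z))/\lambda$ along sequences $\lambda\downarrow0$.
Blow-ups exist by the Arzel\`a-Ascoli theorem. We call $z$ \emph{regular} if
$\phi$ is differentiable at $z$. By Rademacher's theorem, almost all points are
regular. We need three lemmas about an admissible map $\phi$.

\begin{lem}\label{regular}
One has $d'\ge d$. If $d'=d$ and $z$ is regular, then $D\phi(z)$ is standard.
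Moreover, if $\pi$ is its permutation and $u>0$ is small enough, then
\begin{equation}\label{trap}
\dip_P\phi_{\pi(i)}\ge u/(2K)
\end{equation}
for every path $P$ in $U$ which starts at $z$ and meets $\{t_i\le z_i-u\}$.
\end{lem}

\begin{proof}
Fix a regular point $z$ and an index $i$. If $D\phi_j(z)$ is not a positive
multiple of $t_i$, there is $v\in V$ with $v_i=-1$ and $D\phi_j(z)v\ge0$. The dip
of $\phi_j$ on the segment $[z,z+uv]$ is then $o(u)$. By \eqref{sep} this cannot
happen for all $j$. So $D\phi_{\pi(i)}(z)=c_it_i$ for some index $\pi(i)$ and
some $c_i>0$. The map $\pi$ is injective, whence $d'\ge d$.

Let $d'=d$. Then $\sum_ic_it_i=0$ on $V$, so all $c_i$ have the same value $c$,
and $c\le2K$ by the Lipschitz bound. Now apply \eqref{sep} with $P_{\pi(i)}=P$
and with the above segments for all other $j$. This gives
$\dip_P\phi_{\pi(i)}\ge u/K-o(u)$, uniformly in $P$. We obtain \eqref{trap}, and
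taking a segment for $P$ gives $c\ge1/K$.
\end{proof}

For the rest of this section, $d'=d$.

\begin{lem}\label{hull}
Each connected component of a set $\{\phi_j>s\}$ is of the form $\Sigma(a)$.
\end{lem}

\begin{proof}
Write $\psi=\phi_j$. For a path $P$ in $U$, let
$\widehat P=\Sigma(\min_Pt_1,\dots,\min_Pt_d)\subset U$. We claim that
$\psi\ge\min_P\psi$ on $\widehat P$. We may assume that $\widehat P$ is
non-empty, so that its closure contains $P$. For $z\in U$ put
\[
\chi(z)=\sup\bigl\{\min\nolimits_Q\psi:
Q\text{ is a path in $U$ that starts at $z$ and contains }P\bigr\}.
\]
Then $\chi\le\psi$, and $\chi=\min_P\psi$ on $P$. Prefixing a segment to $Q$ shows
that
\[
\chi(z')\ge\min\bigl\{\chi(z),\ \min\nolimits_{[z,z']}\psi\bigr\}.
\]
Hence $\chi$ is $K$-Lipschitz, and it is constant near every point where
$\chi<\psi$. If $z\in\widehat P$ is regular, then for small $u$ every $Q$ as
above meets each of the sets $\{t_i\le z_i-u\}$. So $\chi(z)<\psi(z)$ by
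\eqref{trap}. Thus $D\chi=0$ almost everywhere on the convex set $\widehat P$,
and $\chi$ is constant there. By continuity its value is $\min_P\psi$, which
proves the claim.

Now let $W$ be a component of $\{\psi>s\}$, and $a_i=\inf_Wt_i$. Since $W$ is
open, $W\subset\Sigma(a)$. Every point of $\Sigma(a)$ lies in $\widehat P$ for
some path $P$ in $W$. So $\psi>s$ on $\Sigma(a)$, and $W=\Sigma(a)$.
\end{proof}

A \emph{ridge} is a function $\min\{\alpha t_i,\beta t_k\}$ on $V$, where
$i\ne k$ and $\alpha,\beta>0$.

\begin{lem}\label{ridge}
If $U=\Sigma(b)$ is a simplex, then $\phi$ is standard, or else some blow-up of
$\phi$ has a ridge among its components.
\end{lem}

\begin{proof}
\emph{Case 1: for some $\psi=\phi_j$ and some $s_0$, a component $\Sigma(a)$ of
$\{\psi>s_0\}$ has $a_i>b_i$ and $a_k>b_k$ for two indices $i\ne k$.}

Pick $y$ in this component. For $s_0<s<\psi(y)$, let $\Sigma(a(s))$ be the
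component of $y$ in $\{\psi>s\}$. The functions $a_l(s)$ are non-decreasing, and
$\psi=s$ on $U\cap\partial\Sigma(a(s))$. This set includes the relative interiors
of the $i$-th and $k$-th facets. Fix $s$ at which all $a_l$ are differentiable.
For $s'$ near $s$, the $i$-th facets for $s$ and $s'$ contain relatively interior
points at distance $2|a_i(s')-a_i(s)|$. Hence $a_i'(s)\ge1/(2K)$, and likewise
for $k$. Put $\alpha=1/a_i'(s)$ and $\beta=1/a_k'(s)$.

As $d\ge3$, there is $z\in U$ with $z_i=a_i(s)$, $z_k=a_k(s)$ and $z_l>a_l(s)$
for all other $l$. Let $v\in V$ and $\tau=\min\{\alpha v_i,\beta v_k\}$, say
$\tau=\alpha v_i$. As $\lambda\downarrow0$,
\[
z_i+\lambda v_i=a_i(s+\lambda\tau)+o(\lambda),\qquad
z_k+\lambda v_k\ge a_k(s+\lambda\tau)-o(\lambda).
\]
The errors can be absorbed in a third coordinate, so $z+\lambda v$ is within
$o(\lambda)$ of $U\cap\partial\Sigma(a(s+\lambda\tau))$. Therefore
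$\psi(z+\lambda v)=s+\lambda\tau+o(\lambda)$, and the blow-up of $\psi$ at $z$ is
a ridge.

\smallskip
\emph{Case 2: each component $\Sigma(a)$ of each $\{\phi_j>s\}$ has $a_i>b_i$ for
at most one $i$.}

Fix $\psi=\phi_j$. Call the sets $U\cap\{t_i=\text{const}\}$ the
\emph{$i$-slices}, and let $W_i$ be the union of the $i$-slices on which $\psi$
is constant. By continuity, $W_i$ is closed in $U$. Let $z$ be regular, with
$\pi(i)=j$. By \eqref{trap}, for small $u$ the component $\Sigma(a)$ of $z$ in
$\{\psi>\psi(z)-u/(2K)\}$ satisfies $b_i<z_i-u\le a_i<z_i$. Its boundary in $U$
is then the whole slice $t_i=a_i$, and $\psi$ is constant there. Letting $u\to0$
gives $z\in W_i$. Since regular points are dense, the sets $W_i$ cover $U$.

Suppose that $t\in W_i\cap W_k$ with $i\ne k$. Every slice through a point close
to $t$ meets the $i$-slice or the $k$-slice through $t$. Since the sets $W_l$
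cover $U$, the function $\psi$ is constant near $t$. This contradicts
Lemma~\ref{regular}. So the $W_i$ are disjoint, and one of them is all of $U$.

Thus each $\phi_j$ is a function of a single coordinate, and the permutation of
$D\phi(z)$ does not depend on $z$. The factor $c(z)$ of $D\phi(z)$ is, almost
everywhere, both a function of $z_1$ and a function of $z_2$. It is therefore
almost everywhere constant, and $\phi$ is standard.
\end{proof}

\begin{proof}[Proof of Proposition \ref{affine}]
By Lemmas \ref{regular} and \ref{ridge}, it suffices to show that no admissible
map $V\to V$ has a ridge among its components. Otherwise choose such a map $\phi$
with as many affine components as possible. Let
$\min\{\alpha t_i,\beta t_k\}$ be one of its components, and put
$\ell=\alpha t_i-\beta t_k$.

A blow-up at a point where $\ell\ne0$ has more affine components than $\phi$, so
it has no ridge. By Lemma~\ref{ridge}, $\phi$ is standard on every simplex that
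misses $\{\ell=0\}$, and hence on each of the two half-spaces. By continuity,
each $\phi_j$ is the sum of an affine function and $\gamma_j|\ell|$ for some
$\gamma_j\in\R$. We have $\sum_j\gamma_j=0$, and the ridge has coefficient
$-1/2$. So some $\gamma_j$ is positive, and then
\[
\phi_j=\max\{c\,t_l+\kappa,\ c't_{l'}+\kappa'\},
\]
where $c,c'>0$ and the difference of the two terms is a non-zero multiple of
$\ell$. The coefficient vector of $\ell$ has the three distinct entries
$\alpha,-\beta,0$, so $\ell$ is not proportional on $V$ to a coordinate function.
Hence $l\ne l'$. But then $\{\phi_j>0\}$ is a union of two non-parallel
half-spaces. It is connected and not convex, contrary to Lemma~\ref{hull}.
\end{proof}

\section{Random sheets and product structure}\label{sheets}

Throughout this section, $d\ge3$ and $f$ is a $K$-embedding. All estimates
$O(\cdot)$ and $o(\cdot)$, and the meaning of ``large'', depend only on $K$, $d$
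and $d'$. In particular, they are uniform in $f$ and in the polyhedron.

\medskip\noindent
{\bf A. Typical sheets in one polyhedron.}

Let $a\in X$ have size $R\ge1$. A \emph{sheet} at $a$ is a tuple
$\xi=(\xi_1,\dots,\xi_d)$ of rays, where $\xi_i(0)=a_i$ and $\xi_i(n+1)$ is a
successor of $\xi_i(n)$. Its \emph{vertices} are
\[
\xi(\kk)=\bigl(\xi_1(k_1),\dots,\xi_d(k_d)\bigr)\in\Pol(a),\qquad
\kk\in\Z_{\ge0}^d,\quad \textstyle\sum_ik_i=R .
\]
They form an isometric copy of this set of lattice points. In a \emph{random}
sheet, all successors are chosen uniformly and independently.

Let $\Delta=\{t\in\R^d:t_i>0,\ \sum_it_i=1\}$, which we identify with a simplex
in $V$ by a translation. Fix $x_a\in\Pol(a)$. The \emph{profile} of $\xi$ is
defined by
\[
\phi^\xi(\kk/R)=\bigl(\Phi(\xi(\kk))-\Phi(x_a)\bigr)/R ,
\]
each component being extended to $\overline\Delta$ by its largest $K$-Lipschitz
extension. All profiles lie in one compact subset $\mathcal K$ of
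$C(\overline\Delta,\R^{d'})$, which depends only on $K$, $d$ and $d'$.

Put $r=\lceil\sqrt R\,\rceil$, and let $\ep>0$. An \emph{$(i,m)$-twin} of $\xi$
is a sheet $\eta$ at $a$ such that
\[
\eta_l=\xi_l\ \ (l\ne i),\quad \eta_i(m)=\xi_i(m),\quad
\eta_i(m+r)\ne\xi_i(m+r),\quad \|\phi^\eta-\phi^\xi\|_\infty\le\ep .
\]
We call $\xi$ \emph{$\ep$-generic} if it has an $(i,m)$-twin for every $i$ and
every $m\in\{0,\dots,R\}$.

\begin{lem}\label{generic}
For fixed $\ep$, a random sheet is $\ep$-generic with probability tending to $1$
as $R\to\infty$, uniformly in $f$ and $a$.
\end{lem}

\begin{proof}
Partition $\mathcal K$ into $M$ sets of diameter at most $\ep$, and colour each
sheet by the set that contains its profile. Fix $(i,m)$, and condition on
$\xi_i(m)$ and on all $\xi_l$ with $l\ne i$. The sheets of a given colour which
have no $(i,m)$-twin all have the same vertex $\xi_i(m+r)$, since otherwise two
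of them would be twins. Their conditional probability is thus at most $2^{-r}$.
So $\xi$ fails to be generic with probability at most $d(R+1)M2^{-r}$.
\end{proof}

\begin{lem}\label{limit}
Consider a sequence of $K$-embeddings, points $a$ and $\ep$-generic sheets $\xi$
at $a$, along which $R\to\infty$, $\ep\to0$ and $\phi^\xi\to\phi$ uniformly. Then
$\phi$ is admissible on $\Delta$.
\end{lem}

\begin{proof}
Only \eqref{sep} needs a proof. Let $z,i,u$ and the paths $P_j$ be given. Choose
$\kk$ with $\kk/R\to z$. Choose lattice paths $Q_j$ starting at $\kk$ such that
$Q_j/R$ lies within $o(1)$ of $P_j$, and such that each $Q_j$ ends at a point
with $i$-th coordinate at most $m$, where $m/R\to z_i-u$. Let $\eta$ be an
$(i,m)$-twin of $\xi$, and put $x=\xi(\kk)$ and $y=\eta(\kk)$. Then
\[
\rh(x,y)\ge2(k_i-m-r)=2uR-o(R).
\]
The paths $\xi(Q_j)$ and $\eta(Q_j)$ have the same endpoint, so together they
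join $x$ to $y$. Both profiles tend to $\phi$. Hence
$\Phi_j(y)=\Phi_j(x)+o(R)$, and $\Phi_j\ge\Phi_j(x)-R\dip_{P_j}\phi_j-o(R)$ on
both paths. By \eqref{path},
\[
\rh(f_jx,f_jy)\le2R\dip_{P_j}\phi_j+o(R).
\]
Sum over $j$ and compare with $\rh(fx,fy)\ge2uR/K-o(R)$.
\end{proof}

Such sequences exist, by Lemma~\ref{generic} and compactness. So
Proposition~\ref{affine} gives $d'\ge d$, which is the first assertion of
Theorem~\ref{main}. From now on, $d'=d$.

\begin{pro}\label{follow}
There is a function $\ep(R)\to0$ with the following property. For each $a$ of
large size $R$ there is a standard map $A_a:V\to V$ such that, with probability
at least $1-\ep(R)$, a random sheet $\xi$ at $a$ satisfies
\begin{equation}\label{good}
|\Phi(x)-A_a\Hor(x)|\le\ep(R)R\quad\text{for all vertices $x$ of $\xi$.}
\end{equation}
\end{pro}

\begin{proof}
By compactness, Lemma~\ref{limit} and Proposition~\ref{affine}, the profile of an
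$\ep$-generic sheet is as close as we wish to a standard map, once $\ep$ is small
and $R$ is large. By Lemma~\ref{generic}, with probability $1-o(1)$ there is
therefore a standard map $A^\xi$ with $\Phi=A^\xi\Hor+o(R)$ on the vertices of
$\xi$. It remains to remove the dependence on $\xi$.

Suppose that two such sheets $\xi,\eta$ differ only in the $i$-th ray. They share
the vertices $\xi(R\ee_j)$ for $j\ne i$, where the $\ee_j$ are the unit vectors.
So the data $c,\pi$ and $\bar c,\bar\pi$ of $A^\xi$ and $A^\eta$ satisfy
\[
c\,(\ee_{\pi(j)}-\ee_{\pi(l)})=\bar c\,(\ee_{\bar\pi(j)}-\ee_{\bar\pi(l)})+o(1)
\qquad(j,l\ne i).
\]
Since $d\ge3$ and $c,\bar c\ge1/K$, this forces $\pi=\bar\pi$ and
$c=\bar c+o(1)$. Hence $A^\xi=A^\eta+o(R)$ on $\Hor(\Pol(a))$.

Now let $\xi,\eta$ be independent random sheets, and pass from one to the other
by exchanging one ray at a time. Each intermediate sheet is again a random sheet.
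So $A^\xi=A^\eta+o(R)$ on $\Hor(\Pol(a))$ with probability $1-o(1)$. By Fubini's
theorem we can take $A_a=A^\eta$ for a suitable fixed $\eta$.
\end{proof}

We may assume that $\ep(R)R\ge K$. A sheet satisfying \eqref{good} is called
\emph{good}.

\medskip\noindent
{\bf B. Comparison of polyhedra.}

A given vertex need not lie on a good sheet. We shall reach it through a chain of
shrinking polyhedra. The next lemma shows that $A_a$ can be read off from common
ancestors in the target, and by \eqref{stable} these do not move when the
polyhedron is changed a little.

\begin{lem}\label{branch}
Let $a$ have large size $R$, and let $(A_at)_j=c\,t_j+\beta_j$ for all $j$. Let
$\xi,\eta$ be good sheets at $a$ which differ only in the $i$-th ray. Suppose
that the last common vertex of $\xi_i$ and $\eta_i$ is $\xi_i(m)$, where
$m\le R/2$. Then $x=\xi(R\ee_i)$ and $y=\eta(R\ee_i)$ satisfy
\[
\hor(f_ix\cf f_iy)=c\,(\hor(a_i)+m)+\beta_i+o(R).
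\]
\end{lem}

\begin{proof}
Write $\ep=\ep(R)$, $n=\lceil\sqrt\ep\,R\rceil$ and
$H=c\,(\hor(a_i)+m+n)+\beta_i$. Choose $\kk$ with $k_i=m+n$, and put
$x'=\xi(\kk)$ and $y'=\eta(\kk)$. Then $\rh(x',y')=2n$.

Let $j\ne i$. Transferring $n$ units from $k_i$ to $k_j$ leads from $x'$ and from
$y'$, within the two sheets, to one and the same vertex. Along the way
$\Phi_j\ge\Phi_j(x')-2\ep R$, and also $|\Phi_j(x')-\Phi_j(y')|\le2\ep R$. So
$\rh(f_jx',f_jy')=O(\ep R)$ by \eqref{path}. It follows that
\[
2n/K-O(\ep R)\le\rh(f_ix',f_iy')\le2Kn .
\]
Both $\Phi_i(x')$ and $\Phi_i(y')$ are within $\ep R$ of $H$, so
\[
H-Kn-O(\ep R)\le\hor(f_ix'\cf f_iy')\le H-n/K+O(\ep R).
\]
Next, $x'$ is joined to $x$ within $\xi$ by a path on which $k_i\ge m+n$. Thus
$\hor(f_ix\cf f_ix')\ge H-O(\ep R)$, and likewise for $y$ and $y'$. As
$\ep R=o(n)$, \eqref{stable} gives $f_ix\cf f_iy=f_ix'\cf f_iy'$. As $n=o(R)$,
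the lemma follows.
\end{proof}

\begin{lem}\label{compare}
Put $\delta=1/(5dK^2)$. Let $a$ have large size $R$, and let $b$ arise from $a$
by replacing one coordinate by a descendant at distance $u\le\delta R$. Then
$A_a$ and $A_b$ have the same permutation, and $A_a=A_b+o(R)$ on
$\Hor(\Pol(a))$.
\end{lem}

\begin{proof}
We may assume that the first coordinate is replaced. Couple random sheets $\xi$
at $a$ and $\bar\xi$ at $b$ so that $\bar\xi_i=\xi_i$ for $i\ge2$. Then
\begin{equation}\label{corners}
\rh\bigl(\xi(R\ee_i),\,\bar\xi((R-u)\ee_i)\bigr)=2u\qquad(i\ge2).
\end{equation}
With positive probability both sheets are good. Marking the data of $A_b$ with a
bar, we get for distinct $i,j\ge2$
\[
\bigl|cR(\ee_{\pi(i)}-\ee_{\pi(j)})
-\bar c(R-u)(\ee_{\bar\pi(i)}-\ee_{\bar\pi(j)})\bigr|\le4Ku+o(R)<R/K .
\]
If $\pi(i)\ne\bar\pi(i)$, the left side would be at least $cR\ge R/K$. So
$\pi=\bar\pi$, and we renumber the target trees to make this the identity.

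Fix $i\ge2$ and $m\in\{0,\lfloor R/3\rfloor\}$. Choose a uniformly random ray
among those whose last common vertex with $\xi_i$ is $\xi_i(m)$. Substitute it
for the $i$-th ray of $\xi$ and of $\bar\xi$, obtaining $\eta$ and $\bar\eta$.
Each of the four sheets is distributed as a random sheet, so with positive
probability all four are good. In that event put
\[
x=\xi(R\ee_i),\quad y=\eta(R\ee_i),\quad
\bar x=\bar\xi((R-u)\ee_i),\quad\bar y=\bar\eta((R-u)\ee_i).
\]
By Lemma~\ref{branch}, both $\up(f_ix,f_iy)$ and $\up(f_iy,f_ix)$ equal
$c(R-m)+o(R)\ge R/(2K)$. By \eqref{corners}, $\rh(fx,f\bar x)$ and
$\rh(fy,f\bar y)$ are at most $2K\delta R<R/(2K)$. So \eqref{stable} gives
$f_ix\cf f_iy=f_i\bar x\cf f_i\bar y$. Applying Lemma~\ref{branch} at $a$ and at
$b$, we find
\[
c\,(\hor(a_i)+m)+\beta_i=\bar c\,(\hor(a_i)+m)+\bar\beta_i+o(R).
\]
This holds for both values of $m$, hence by linearity for all $m\in[0,R]$. So the
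components $i\ge2$ of $A_a$ and $A_b$ agree up to $o(R)$ on $\Hor(\Pol(a))$. The
first components do as well, because the components of each map sum to zero.
\end{proof}

Any two points $a,a'$ of large size can be reached from $a\cf a'$ by steps with
$u=1$. So all the maps $A_a$ with $a$ of large size have the same permutation. We
renumber the target trees once and for all to make it the identity.

\begin{pro}\label{sublinear}
There is a function $\omega(R)=o(R)$ such that for all $x,y\in\DL$ there is
$c\in[1/K,2K]$ with
\[
\bigl|\Phi(x)-\Phi(y)-c\,(\Hor(x)-\Hor(y))\bigr|\le\omega(\rh(x,y)).
\]
\end{pro}

\begin{proof}
Fix a large $R_0\ge2/\delta$. It suffices to show that
$\Phi(x)=A_a\Hor(x)+o(R)$ for \emph{every} $x\in\Pol(a)$, when $a$ has size
$R\ge R_0$. Indeed, one then takes $a=x\cf y$, and pairs at bounded distance
cause only a bounded error.

Some $i$ has $\rh(a_i,x_i)\ge R/d$. Move $a_i$ by $\lfloor\delta R\rfloor$ steps
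towards $x_i$, and repeat with the new point and its size until the size drops
below $R_0$. This gives $a=a^0\lle\dots\lle a^n\lle x$, where $a^k$ has size at
most $(1-\delta/2)^kR$. The errors from Lemma~\ref{compare} along this chain
therefore add up to $o(R)$, so $A_a\Hor(x)=A_{a^n}\Hor(x)+o(R)$. The last
polyhedron has bounded diameter and contains a good sheet. Hence
$\Phi(x)=A_{a^n}\Hor(x)+O(1)$.
\end{proof}

\medskip\noindent
{\bf C. From sublinear to bounded errors.}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1.} Write $x\to_iz$ if $x,z\in\DL$ satisfy $x_i\lle z_i$ and
$z_l\lle x_l$ for all $l\ne i$. There is then a path from $x$ to $z$ whose $n$-th
vertex is at distance $2n$ from $x$ and has $i$-th Busemann value $\hor(x_i)+n$.
By Proposition~\ref{sublinear}, at this vertex
$\Phi_i\ge\Phi_i(x)+n/K-\omega(2n)\ge\Phi_i(x)-O(1)$. So \eqref{path} gives a
constant $C_1$ such that
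\begin{equation}\label{mono}
x\to_iz\quad\Longrightarrow\quad\up(f_ix,f_iz)\le C_1 .
\end{equation}
If $x_i=y_i$, then some $z$ satisfies both $x\to_iz$ and $y\to_iz$: take
$z_l=x_l\cf y_l$ for $l\ne i$, and for $z_i$ a suitable descendant of $x_i$. Then
$\hor(f_ix\cf f_iy)\ge\min\{\Phi_i(x),\Phi_i(y)\}-C_1$, and therefore
\begin{equation}\label{weak}
x_i=y_i\quad\Longrightarrow\quad\rh(f_ix,f_iy)\le\omega(\rh(x,y))+2C_1 .
\end{equation}

\emph{Step 2.} Let $x_i=y_i=v$. Choose $v'$ with $\hor(v')=\hor(v)$ and
$\rh(v,v')=2r$, and let $x',y'$ arise from $x,y$ by substituting $v'$ for $v$. By
\eqref{weak}, $\rh(f_lx,f_lx')=o(r)$ for $l\ne i$. Hence
$\rh(f_ix,f_ix')\ge2r/K-o(r)$, while $\Phi_i(x)-\Phi_i(x')=o(r)$. We can thus fix
$r$, depending only on $K$ and $d$, so that $\up(f_ix,f_ix')$ and
$\up(f_ix',f_ix)$ exceed $C_1$, and likewise for $y,y'$.

Choose $z$ with $x,y\to_iz$ and $z'$ with $x',y'\to_iz'$. By \eqref{mono} and
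\eqref{stable},
\[
f_ix\cf f_ix'=f_iz\cf f_iz'=f_iy\cf f_iy' .
\]
This vertex is within $2Kr$ of $f_ix$ and of $f_iy$, so
$\rh(f_ix,f_iy)\le4Kr$. Define $g_iv=f_ix$ for an arbitrarily chosen $x$ with
$x_i=v$. Then $\rh(f_ix,g_ix_i)=O(1)$ for all $x$, and $g_i$ maps neighbours to
points at bounded distance.

\emph{Step 3.} We have $\sum_i\hor(g_ix_i)=O(1)$ on $\DL$. Varying one coordinate
within its horocycle shows that $\hor(g_iv)=\beta_i+\gamma_i(\hor(v))+O(1)$, with
constants $\beta_i$ and functions $\gamma_i:\Z\to\Z$ such that $\gamma_i(0)=0$.
Moreover, $\sum_i\gamma_i(k_i)=O(1)$ whenever $\sum_ik_i=0$.

Taking two non-zero entries gives $\gamma_i(k)=-\gamma_j(-k)+O(1)$ for $i\ne j$.
Since $d\ge3$, all $\gamma_i$ agree up to $O(1)$. Taking three entries gives
$\gamma_1(k+l)=\gamma_1(k)+\gamma_1(l)+O(1)$. By the classical argument of
{\sc Hyers}~\cite{Hy}, $k\mapsto\lim_n2^{-n}\gamma_1(2^nk)$ is additive and within
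$O(1)$ of $\gamma_1$. Therefore
\[
\hor(g_iv)=c\,\hor(v)+\beta_i+O(1)
\]
with one number $c$ for all $i$. Proposition~\ref{sublinear} shows that
$c\in[1/K,2K]$.

\emph{Step 4.} Following the geodesic from $u$ to $v$ in $T_i$, we obtain
\begin{equation}\label{lower}
\hor(g_iu\cf g_iv)\ge c\,\hor(u\cf v)+\beta_i-O(1).
\end{equation}
For the reverse inequality, let $r$ be a large constant. If $u$ or $v$ is within
$r$ of $u\cf v$, the inequality follows from Step~3. Otherwise let $u',v'$ be the
points between $u\cf v$ and $u,v$, respectively, at distance $r$ from $u\cf v$.
They are coordinates of two points of $\DL$ that agree in all other coordinates.
So $\rh(g_iu',g_iv')\ge2r/K-O(1)$, and both $\up(g_iu',g_iv')$ and
$\up(g_iv',g_iu')$ are at least $r/K-O(1)$. By \eqref{lower}, $\up(g_iu',g_iu)$
and $\up(g_iv',g_iv)$ are bounded independently of $r$. For large $r$,
\eqref{stable} now gives $g_iu\cf g_iv=g_iu'\cf g_iv'$. The Busemann value of
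this vertex is at most $\hor(g_iu')=c\,\hor(u\cf v)+\beta_i+O(r)$. Thus $g_i$ is
a rough similarity with ratio $c$ and bounded error.
\end{proof}

\section{Quasi-isometry classes}\label{classes}

The following lemma is essentially due to {\sc Cooper}~\cite{Co}. We include a
proof along his lines.

\begin{lem}\label{cooper}
Let $g:\T_q\to\T_{q'}$ be a rough similarity with ratio $c$ whose image is within
bounded distance of every vertex. Then $q=(q')^c$, and $c$ is rational.
\end{lem}

\begin{proof}
The map $g$ has fibres of bounded size and multiplies distances by $c$ up to a
bounded error. Counting vertices in large balls gives $q=(q')^c$.

Let $\partial^*\T_q$ be the set of ends other than the distinguished one, with
the metric $q^{-\hor(\zeta\cf\zeta')}$. Its balls correspond to the vertices of
the tree. Let $\mu$ be the measure which gives each ball its diameter as mass,
and define $\mu'$ on $\partial^*\T_{q'}$ likewise. Both $g$ and its coarse
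inverse are rough similarities. As $q=(q')^c$, they induce mutually inverse
bi-Lipschitz maps, say $F:\partial^*\T_q\to\partial^*\T_{q'}$ and $F^{-1}$.

For a ball $B$, the diameter of $F(B)$ and its distance from its complement are
comparable with $\mu(B)$. So $F(B)$ is a union of $n$ balls of equal diameter
$(q')^{-l}$ comparable with $\mu(B)$, where $n$ is bounded. Put
$\lambda(B)=\mu'(FB)/\mu(B)$. Then $\lambda$ is bounded, and
$\lambda(B')/\lambda(B)$ takes only finitely many values as $B$ ranges over all
balls and $B'$ over the $q$ maximal proper sub-balls of $B$.

Choose $B$ with $\lambda(B)$ so close to $\sup\lambda$ that none of the values
greater than $1$ can occur at $B$. Since $\lambda(B)$ is the mean of the
$\lambda(B')$, these are all equal to $\lambda(B)$. By induction, $\lambda$ is
constant on all sub-balls of $B$. So $q^{-k}\mu'(FB)=n_k(q')^{-l_k}$ for all
$k\ge0$, with integers $l_k$ and bounded positive integers $n_k$. Two of the
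$n_k$ coincide, and then a positive power of $q$ is a power of $q'$.
\end{proof}

\begin{thm}\label{classif}
Let $d\ge3$ and $d'\ge2$. The graphs $\DL(q_1,\dots,q_d)$ and
$\DL(q'_1,\dots,q'_{d'})$ are quasi-isometric if and only if $d=d'$ and, after
reordering, there are positive integers $r,s,p_1,\dots,p_d$ with
\[
q_i=p_i^r\quad\text{and}\quad q_i'=p_i^s\qquad\text{for all }i .
\]
\end{thm}

\begin{proof}
Sufficiency is \cite[(3.19)]{BNW}, which states that $\DL(p_1^s,\dots,p_d^s)$ is
quasi-isometric with $\DL(p_1,\dots,p_d)$. Conversely, let $f$ be a
quasi-isometry. Theorem~\ref{main}, applied first to $f$ and then to a coarse
inverse, gives $d=d'$. Each $g_i$ is coarsely onto, because $f$ is coarsely onto
and $\DL'$ projects onto each of its trees. By Lemma~\ref{cooper},
$q_i=(q'_{\pi(i)})^{r/s}$ for all $i$, where $c=r/s$ in lowest terms. Unique
factorization provides the $p_i$.
\end{proof}

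\begin{thm}\label{unimod}
For $d\ge3$ and $\DL=\DL(q_1,\dots,q_d)$, the following are equivalent.
\begin{enumerate}
\item[(i)] $q_1=\dots=q_d$.
\item[(ii)] $\DL$ is quasi-isometric with a finitely generated group.
\item[(iii)] $\DL$ is quasi-isometric with a unimodular, compactly generated,
locally compact group.
\end{enumerate}
\end{thm}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is \cite[(3.21)]{BNW}, and
(ii)$\Rightarrow$(iii) is trivial. For the remaining one we use a counting
argument of mass transport type; for two factors, compare the appendix of
\cite{DeNi}.

Let $G$ be a group as in (iii), with a left-invariant word metric. Let
$\theta:G\to\DL$ be a quasi-isometry with coarse inverse $\bar\theta$, and put
$o=\theta(1)$. The maps $f^\gamma(x)=\theta(\gamma^{-1}\bar\theta(x))$, for
$\gamma\in G$, are quasi-isometries of $\DL$ with uniform constants. Up to a
uniformly bounded error, $f^\gamma$ sends $\theta(\gamma)$ to $o$ and $o$ to
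$\theta(\gamma^{-1})$. By Theorem~\ref{main} and Lemma~\ref{cooper}, its
permutation and ratio satisfy $q_l=q_{\pi(l)}^c$ for all $l$. Multiplying over
$l$ gives $c=1$, and so $q_{\pi(l)}=q_l$.

For $i\ne j$, let $E_{i,j}(x;n,C)$ be the set of all $y\in\DL$ such that
\[
|\up(y_l,x_l)-n\delta_{l,i}|\le C\quad\text{and}\quad
|\up(x_l,y_l)-n\delta_{l,j}|\le C\qquad\text{for all }l .
\]
This set has $q_i^n$ elements when $C=0$, and $O(q_i^n)$ elements for each fixed
$C$. Also, $y\in E_{i,j}(x;n,C)$ if and only if $x\in E_{j,i}(y;n,C)$.

Fix a compact neighbourhood $B$ of $1$ in $G$, and let $W_n$ be the union of the
sets $\bar\theta(y)B$ with $y\in E_{i,j}(o;n,0)$. These sets have bounded
overlap, so the Haar measure of $W_n$ is at least a positive constant times
$q_i^n$. For $\gamma\in W_n$ we have $o\in E_{j,i}(\theta(\gamma);n,C)$. Applying
$f^\gamma$ and Theorem~\ref{main}, we get
\[
\theta(\gamma^{-1})\in E_{\pi(j),\pi(i)}(o;n,C'),\qquad q_{\pi(j)}=q_j ,
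\]
with $C,C'$ independent of $n$ and $\gamma$. So $\theta(W_n^{-1})$ has
$O(q_j^n)$ points, and $W_n^{-1}$ has measure $O(q_j^n)$. In a unimodular group,
inversion preserves Haar measure. Hence $q_i\le q_j$ for all $i\ne j$.
\end{proof}

\section{Cayley graphs with equal branching numbers}\label{Cay}

Let $\Af$ be the group of all maps $(g_1,\dots,g_d)$ of $X=\T_q^d$ that preserve
$\DL_d(q)$, where each $g_i$ is an automorphism of $\T_q$ fixing the
distinguished end. By \cite[(2.7)]{BNW}, $\Aut(\DL_d(q))$ is the semidirect
product of $\Af$ with the symmetric group that permutes the $d$ trees. In
particular, it acts on $X$ and preserves order and size. The graph is a Cayley
graph precisely when some group of automorphisms acts simply transitively on its
vertices.

\begin{thm}\label{cayley}
Suppose that $\Gamma\le\Aut(\DL_d(q))$ is simply transitive. Let $p$ be a prime
divisor of $q$, and $w$ the largest power of $p$ dividing $q$.
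\begin{enumerate}
\item[(i)] If $\Gamma\le\Af$, then $d\le w+1$.
\item[(ii)] In any case, $d\le4w(2+\log_2w)$.
\item[(iii)] If $q=2$, then $d\le3$.
\end{enumerate}
In particular, $\DL_d(2)$ is a Cayley graph if and only if $d\le3$.
\end{thm}

We begin with some counting. Put $N=\Gamma\cap\Af$, and let $X_n$ be the set of
points of size $n$, so that $X_0=\DL_d(q)$. An element of $N$ that fixes $a$ also
fixes every $b\lle a$. If it fixes $a$ and $a'$, then it fixes every point each
of whose coordinates is taken from $a$ or $a'$.

For $a\in X_n$ with $n\ge1$, the stabilizer $\Gamma_a$ acts freely on the $dq^n$
points of $\Pol(a)$ that differ from $a$ in a single coordinate. So
$|\Gamma_a|\le dq^n$. For a $\Gamma$-set $Z$ with finitely many orbits and finite
stabilizers, let $\|Z\|=\sum1/|\Gamma_z|$, summed over representatives of the
orbits. If an equivariant map $Z\to Z'$ has all fibres of cardinality $k$, then
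$\|Z\|=k\|Z'\|$. If they have at most $k$ elements, then $\|Z\|\le k\|Z'\|$.

Apply this to the set of pairs $(a,x)\in X_n\times X_0$ with $a\lle x$. Its
fibres over $X_0$ have $\binom{d+n-1}{n}$ elements, and those over $X_n$ have
$q^n$ times as many. Since $\|X_0\|=1$,
\begin{equation}\label{mass}
\|X_n\|=q^{-n}.
\end{equation}
Consequently $|\Gamma_a|\ge q^n$ for all $a\in X_n$, and equality for one $a$
implies that $\Gamma$ is transitive on $X_n$. Comparing denominators in
\eqref{mass}, we also see that $w^n$ divides $|\Gamma_a|$ for some $a\in X_n$.

\begin{proof}[Proof of Theorem \ref{cayley}]
(i) We use the Sylow argument familiar from the theory of translation nets; see
{\sc Jungnickel}~\cite{Ju}. For some $a\in X_2$ there is a subgroup
$P\le\Gamma_a$ of order $w^2$. As $pw$ does not divide $q$, the group $P$ has an
orbit of length at most $w$ on the successors of $a_i$. Let $P_i$ be the
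stabilizer of a point in this orbit, so that $|P_i|\ge w$. For $i\ne j$, the
group $P_i\cap P_j$ fixes a point of $X_0$ and is trivial. Hence
$d(w-1)\le w^2-1$.

\smallskip
(ii) Let $n$ be minimal such that $\Theta=\{a\in X_n:p\text{ divides }|N_a|\}$ is
non-empty. Such an $n$ exists, because $[\Gamma_a:N_a]\le d!$, and $n\ge1$.

Let $r\ge1$ and $b\in X_{n+r}$, and let $P$ be a Sylow $p$-subgroup of $N_b$. By
minimality, $P$ acts freely on the $q^{r+1}$ points of $X_{n-1}$ obtained from
$b$ by descending in the first tree. So $|P|\le w^{r+1}$. Suppose that
$b\lle a\in\Theta$. An element of order $p$ in $N_a$ is conjugate within $N_b$ to
an element of $P$, and $N_b$ preserves $\Hor$. So some non-trivial element of $P$
fixes a point $a'$ with $\Hor(a')=\Hor(a)$. The same element cannot do this for
two different vectors $\Hor(a)$, since it would then fix a point of $X_{n-1}$.

Thus at most $w^{r+1}-1$ such vectors occur, and at most $(w^{r+1}-1)q^r$ points
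$a\in\Theta$ satisfy $b\lle a$. Counting the pairs $(b,a)$ as before,
\[
\binom{d+r-1}{r}\|\Theta\|\le(w^{r+1}-1)\,q^r\,q^{-n-r}.
\]
Since $\|\Theta\|\ge1/(dq^n)$, we obtain
\begin{equation}\label{binom}
\binom{d+r-1}{r}\le d\,(w^{r+1}-1)\qquad\text{for all }r\ge1 .
\end{equation}
The left side is at least $d^r/r!$, and $r!\le r^{r-1}$. For $r\ge2$ this gives
$d\le r\,w^{1+2/(r-1)}$. Now take $r=1+\lceil\log_2w\rceil$.

\smallskip
(iii) With $w=2$ and $r=5$, \eqref{binom} gives $d\le6$. So assume that
$d\in\{4,5,6\}$. For $a\in X_n$ with $n\ge1$, define a homomorphism
$s^a:N_a\to(\Z/2\Z)^d$ by setting $s^a_i(z)=1$ precisely when $z$ exchanges the
two successors of $a_i$. We record three facts.

\begin{enumerate}
\item[(1)] \emph{If $z\ne1$, then $s^a(z)$ has at most $n-1$ zeros.} Otherwise
$z$ fixes a point of $X_0$.
\item[(2)] \emph{One has $|N_a|\le2$ on $X_2$ and $|N_b|\le4$ on $X_3$.} For
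$a\in X_2$, the group $N_a$ acts freely on four points, and order $4$ would give
$d\le3$ as in (i). For $b\in X_3$, the kernel of $s^b_1$ is $N_a$ for some
$a\in X_2$.
\item[(3)] \emph{If $n$ is even, every involution $g\in\Gamma_a$ lies in $N$.}
Otherwise $g$ exchanges two trees $T_i$ and $T_j$. Replacing $a_i$ by a successor
and $a_j$ by the image of that successor gives a fixed point in $X_{n-2}$. By
induction, $g$ fixes a point of $X_0$, which is impossible.
\end{enumerate}

Let $a\in X_2$ be any point such that $4$ divides $|\Gamma_a|$; we know that one
exists. By (2) and (3), $\Gamma_a$ has a unique involution $z$, and
$N_a=\{1,z\}$. So $z=g^2$ for some $g\in\Gamma_a$. The permutation $\sigma$ of
the trees induced by $g$ satisfies $\sigma^2=1$. If $\sigma(i)=i$, then
$s^a_i(z)=0$, because $z$ is the square of $g$. Conversely, the zero set of
$s^a(z)$ is $\sigma$-invariant and has at most one element. So the zeros of
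$s^a(z)$ are exactly the fixed points of $\sigma$. By parity, there is none when
$d\in\{4,6\}$, and exactly one when $d=5$.

We claim that $|N_{a'}|=2$ for all $a'\in X_2$. The group $\Gamma_{a'}$ has order
at least $4$, and it acts freely on the sets of $4d$ and $4\binom d2$ points of
$\Pol(a')$ which differ from $a'$ in one and in two coordinates. So its order is
$4$ or $8$ when $d=4$, and $4$, $6$ or $12$ when $d=6$. In both cases the claim
follows from (2) and (3). When $d=5$, the group $\Gamma_a$ centralizes $z$ and
hence preserves the tree where $s^a(z)$ vanishes. It then acts freely on four
points. So $|\Gamma_a|=4$, the group $\Gamma$ is transitive on $X_2$, and the
claim follows again.

Consequently, for $b\in X_3$, each of the $d$ functions $s^b_i$ vanishes at some
non-trivial element of $N_b$. By (1) and (2) we have $|N_b|=4$, and the three
non-trivial vectors $s^b(y)$ have at least $d$ zeros in total.

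\smallskip
\emph{Case $d=4$.} Here $4$ divides $|\Gamma_{a'}|$ for all $a'\in X_2$. So by
the above, no non-trivial element of $N$ fixes a point of $X_1$. Each of the
three vectors therefore has at most one zero, a contradiction.

\emph{Case $d=6$.} Let $b$ arise from $a$ by replacing $a_1$ by its predecessor.
Then $s^b(z)$ has exactly one zero. The total number of zeros is at most
$1+2+2<6$, a contradiction.

\emph{Case $d=5$.} We may assume that $\sigma=(2\,3)(4\,5)$. Let $b\in X_4$ arise
from $a$ by replacing $a_1$ by its ancestor at distance $2$. Then $g$ fixes $b$,
and $s^b(z)=(0,1,1,1,1)$. For $i\ne j$, the groups $\ker s^b_i$ and
$\ker s^b_i\cap\ker s^b_j$ are stabilizers in $N$ of points of $X_3$ and $X_2$.
They have orders $4$ and $2$, so $s^b_i\ne s^b_j$. A group is never the union of
two proper subgroups, so some $y\in N_b$ satisfies both $s^b_2(y)\ne s^b_3(y)$
and $s^b_4(y)\ne s^b_5(y)$. Now $(yg)^2=y\cdot gyg^{-1}\cdot z$ has image
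\[
s^b(y)+\sigma s^b(y)+s^b(z)=0
\]
under $s^b$. By (1), $(yg)^2=1$. Thus $yg$ is an involution in
$\Gamma_b\setminus N$, contrary to (3).

This proves (iii). The last assertion of the theorem follows, since
\eqref{BNWcond} holds for $q=2$ and $d\le3$.
\end{proof}

\begin{rmk}
The groups constructed in \cite{BNW} lie in $\Af$. So \eqref{BNWcond} is
necessary and sufficient for $\Af$ to contain a simply transitive subgroup. For
$q>2$, we do not know whether a group which permutes the trees can act simply
transitively when \eqref{BNWcond} fails. By Theorem~\ref{cayley}(ii), this
concerns only finitely many $d$ for each $q$.
\end{rmk}

\end{document}
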